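# Loop Group Symmetry of Solvable Random Block Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the circular version of the block ensembles of Rider and Valkó. Their eigenvalues, for all matrix sizes, are the quadrature nodes of one random $r\times r$ matrix-valued measure. We show that this measure has symmetries expected of the $GL_r(\mathbb C)/U(r)$ Wess–Zumino–Witten model. With the invariant distribution on its total mass, its law is quasi-invariant under all smooth complex loops and invariant under Möbius maps. For polynomial loops of determinant one, the Radon–Nikodym derivative is a ratio of Toeplitz determinants at level $2r+s$. After an explicit change of measure, the principal minors produce $r$ independent Gaussian free fields. The proofs rest on exact finite-dimensional identities and cover every block size and coupling.

## 1 Introduction

Dumitriu and Edelman [7] realized the Gaussian beta ensemble as the spectrum of a tridiagonal matrix with independent entries. Killip and Nenciu [14] did the same on the unit circle $\mathbb T$, using a CMV matrix with independent Verblunsky coefficients. Listed in reverse order, these coefficients do not depend on the size of the matrix, so they define a single random measure. For $\beta\ge2$, Chhaibi and Najnudel [4] identified it as the normalized exponential of a Gaussian free field. Its law therefore has symmetries that are invisible in the matrix entries: it transforms simply under multiplication by smooth functions and under Möbius maps.

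Rider and Valkó [18] introduced block versions of the Dumitriu–Edelman model, with block size $r$ and a parameter $s\ge0$. They computed the eigenvalue density in several cases, one of which resembles the Moore–Read quantum Hall state [15]. They asked whether such densities occur naturally, observed that $s$ has no evident meaning as an inverse temperature, and proposed circular versions as a next step. We address all three points in the complex case, by exhibiting the non-abelian symmetry behind these ensembles.

Fix $r\ge1$, $\kappa>0$ and $\delta>r-1-\kappa$. Let $\alpha_0,\alpha_1,\dots$ be independent complex $r\times r$ matrices, where $\alpha_k$ has density proportional to

$$\det(I-\alpha^*\alpha)^{\kappa(k+1)+\delta-r}\qquad\text{on }\{\alpha^*\alpha<I\}.\tag{1.1}$$

Let $\mu$ be the positive matrix-valued measure on $\mathbb T$ with $\mu(\mathbb T)=I$ and these Verblunsky coefficients. Denote its law by $\mathbf P_r^\delta$. The Rider–Valkó ensembles correspond to $\kappa=r+s$ and $\delta=0$.

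To state the symmetries we release the total mass. Give the positive definite matrices $c$ the measure $\det(c)^{\delta-r}dc$, and write $c=b^*b$ with $b$ upper triangular with positive diagonal. Let $\mathcal M$ be the $\sigma$-finite law of $\nu=b^*\mu b$, with $c$ and $\mu$ independent. Set

$$c_k=\int z^k\,d\nu,\qquad D_n(\nu)=\det(c_{j-i})_{i,j=0}^n .$$

A loop $g:\mathbb T\to GL_r(\mathbb C)$ and a Möbius map $\psi$ of the unit disc act by

$$\nu^g=g^*\nu g,\qquad \psi\nu=\psi_*\big(|\psi'|^{\omega}\nu\big),\qquad \omega=1+\frac{r+\delta}{\kappa}.$$

**Theorem 1.1.** *For all $r,\kappa,\delta$ as above, the following hold.*

*(i) $\mathcal M$ is quasi-invariant under $\nu\mapsto\nu^g$ for every smooth loop $g:\mathbb T\to GL_r(\mathbb C)$.*

*(ii) If $g\in SL_r(\mathbb C[z,z^{-1}])$, then $\tau(g,\nu)=\lim_n D_n(\nu^g)/D_n(\nu)$ exists in $(0,\infty)$ for $\mathcal M$-almost every $\nu$. For all measurable $F\ge0$,*

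$$\int F(\nu^g)\,\tau(g,\nu)^{-(\kappa+r)}\,d\mathcal M=\int F\,d\mathcal M.\tag{1.2}$$

*(iii) $\mathcal M$ is invariant under $\nu\mapsto\psi\nu$ for every Möbius map $\psi$ of the disc.*

In particular, the complex loop group and the Möbius group act unitarily on $L^2(\mathcal M)$.

Here is how to read (1.2). For a smooth positive density $w$, Widom's theorem [19] gives $D_n(w)\sim G(w)^{n+1}E(w)$, so $\tau(g,w)=E(g^*wg)/E(w)$. Thus $\mathcal M$ transforms like the formal measure $E(w)^{-(\kappa+r)}\prod_z dw(z)$. With $\log E$ as the classical action, this is the boundary law one expects for the Wess–Zumino–Witten (WZW) model with target $GL_r(\mathbb C)/U(r)$ [10]. The Rider–Valkó parameter then determines the *level*, which is $\kappa+r=2r+s$.

Two further predictions of that theory come out correctly. The free fields of Theorem 1.3 below have coupling equal to the level minus $r$. Also, for $\delta=0$, part (iii) gives $\nu$ the scaling dimension $-r/\kappa$. This is the sum of the Sugawara value $-(r-1/r)/\kappa$ and the contribution $-1/(r\kappa)$ of the determinant. These comparisons are for orientation only, and no proof uses them.

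Measures on loop groups governed by Toeplitz determinants were introduced, for compact groups, by Pickrell [17]. The closest recent work is that of Baverez, who studied unitarising measures for Kac–Moody algebras [1] and used Kac–Moody symmetry to construct a non-abelian multiplicative chaos on the circle [2]. An earlier matrix-valued chaos appears in [3]. Guillarmou, Kupiainen and Rhodes [11] constructed the $SL_2(\mathbb C)/SU(2)$ model on surfaces from free fields, at levels above 3. On the physics side, Kac–Moody algebras arise in the large size limit of Chern–Simons matrix models, whose ground states are powers of the determinant in (1.3) below [6, 12]. What is new here is an explicit random matrix law with group-level symmetry under complex loops, in every rank and at every level above $r$. We do not prove that it coincides with the objects of [2] or [11], and we do not treat real or quaternion blocks.

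We next state the consequences for the finite ensembles and the Gaussian structure. Section 2 collects facts about block Toeplitz forms, and Section 3 treats the finite ensembles. Parts (ii) and (iii) of Theorem 1.1 are proved in Sections 4 and 5. Section 6 concerns corners, and Section 7 proves part (i).

### 1.1 Circular block ensembles

Let $U_n$ be the $rn\times rn$ unitary block CMV matrix with coefficients $\alpha_0,\dots,\alpha_{n-2}$, followed by an independent Haar unitary $r\times r$ matrix. Its spectral measure has the same moments as $\mu$ up to order $n-1$. Its eigenvalues $z_1,\dots,z_{rn}$ are thus quadrature nodes of $\mu$.

For $Q\in U(rn)$, let $M(z,Q)$ be the square matrix with entries $z_j^kQ_{ij}$. Its rows are indexed by $j$, and its columns by $0\le k<n$, $1\le i\le r$. Write $\Delta$ for the Vandermonde determinant.

**Theorem 1.2.** *Let $\kappa=r+s$ with $s\ge0$, and let $\delta=0$.*

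*(a) With $Q$ Haar distributed, the eigenvalue density of $U_n$ is proportional to*

$$|\Delta(z)|^2\;\mathbb E\,|\det M(z,Q)|^{2s}.\tag{1.3}$$

*For $s=1$ this is proportional to $|\Delta(z)|^2\sum\prod_{j=1}^r|\Delta(\mathcal A_j)|^2$, summed over partitions of the points into $r$ sets of size $n$. For $r=s=2$ it is proportional to the squared Moore–Read state*

$$|\Delta(z)|^4\,\Big|\operatorname{Pf}\Big(\frac{\mathbf 1_{i\ne j}}{z_i-z_j}\Big)\Big|^2 .$$

*(b) As $n\to\infty$, the traces $\operatorname{tr}U_n^m$, $m\ge1$, converge almost surely to independent centered complex Gaussians with variances $mr/(r+s)$.*

Formula (1.3) is the circular form of the density in [18, Section 3]. Comparing (b) with the scalar case [13] shows that $2(r+s)/r$ is the inverse temperature seen by macroscopic fluctuations.

### 1.2 Corners and free fields

Put $H_n=D_n/D_{n-1}$ and $[f,g]=\sum_m|m|\hat f(m)\hat g(-m)$. We show in Section 2 that the limits

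$$H(\nu)=\lim_n n^{r^2/\kappa}H_n(\nu),\qquad [\varphi(\nu),f]=\lim_n\frac{d}{dt}\Big|_{t=0}\log D_n(e^{tf}\nu)\tag{1.4}$$

exist almost everywhere, for real trigonometric polynomials $f$ of mean zero. The second limit defines a formal Fourier series $\varphi(\nu)$ of mean zero. For a smooth density $w$ it would be $\log\det w$ minus its mean.

Let $\mu^{(j)}$ be the upper left $j\times j$ corner of $\mu$. When (1.4) is applied to it, $j$ replaces $r$.

**Theorem 1.3.** *Fix $\kappa>0$.*

*(a) For $r\ge2$, the corner $\mu^{(r-1)}$ has law $\mathbf P_{r-1}^{r}$ under $\mathbf P_r^{r-1}$.*

*(b) There is a probability measure $\widetilde{\mathbf P}_r\propto\prod_{j<r}H(\mu^{(j)})^{-2}\,\mathbf P_r^{r-1}$, equivalent to every $\mathbf P_r^\delta$. Under it $\mu^{(j)}$ has law $\widetilde{\mathbf P}_j$, and $\widetilde{\mathbf P}_1=\mathbf P_1^0$.*

*(c) Under $\widetilde{\mathbf P}_r$, the fields $\varphi_j=\varphi(\mu^{(j)})-\varphi(\mu^{(j-1)})$, $1\le j\le r$, are independent centered Gaussian fields with covariance $-\frac2\kappa\log|z-w|$. Here $\varphi(\mu^{(0)})=0$.*

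The law $\mathbf P_1^0$ is the one studied in [4], with $\beta=2\kappa$. For $\kappa\ge1$ it is the law of the normalized multiplicative chaos of the field in (c), and for $\kappa<1$ it gives purely atomic measures. By unitary invariance, the law of $v^*\mu v$ is equivalent to $\mathbf P_1^0$ for every unit vector $v$. So $\mu$ is non-atomic exactly when $\kappa\ge1$, whatever the block size.

## 2 Preliminaries

### 2.1 Block Toeplitz forms

We recall some facts from [5, Section 3]. For vector or matrix Laurent polynomials, write $\langle p,q\rangle=\int p^*d\nu\,q$. Multiplication by $z$ is an isometry, and $\langle p,q\rangle_{\nu^g}=\langle gp,gq\rangle_\nu$. Let $V_n$ be the span of the vectors $z^ke_i$, $0\le k\le n$. Their Gram determinant is $D_n$, and we set $D_{-1}=1$.

Let $\Phi_n=z^nI+A_nz^{n-1}+\cdots$ be orthogonal to $V_{n-1}$. Let $\Psi_n$ have degree at most $n$, satisfy $\Psi_n(0)=I$, and be orthogonal to $zV_{n-1}$. Starting from $X_0=Y_0=b$, define

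$$\langle\Psi_n,z\Phi_n\rangle=Y_n^*\alpha_nX_n,\quad X_{n+1}=(I-\alpha_n^*\alpha_n)^{1/2}X_n,\quad Y_{n+1}=(I-\alpha_n\alpha_n^*)^{1/2}Y_n.\tag{2.1}$$

Then $R_n:=\langle\Phi_n,\Phi_n\rangle=X_n^*X_n$ and $L_n:=\langle\Psi_n,\Psi_n\rangle=Y_n^*Y_n$, both with determinant $H_n$. The Szegő recursion reads

$$\Phi_{n+1}=z\Phi_n-\Psi_nY_n^{-1}\alpha_nX_n,\qquad \Psi_{n+1}=\Psi_n-z\Phi_nX_n^{-1}\alpha_n^*Y_n.\tag{2.2}$$

The $\alpha_n$ are the Verblunsky coefficients of $\mu$. Other conventions differ by adjoints or by unitary factors determined by earlier coefficients. This does not affect (1.1).

We will use the following description of positive definite completions. Suppose all inner products among a subspace $U$ and vectors $x,y_1,\dots,y_m$ are known, except for the $\langle y_i,x\rangle$. Let $\sigma=\operatorname{dist}^2(x,U)$, and let $G$ be the Gram matrix of the $y_i$ modulo $U$. The possible vectors $(\langle y_i,x\rangle)_i$ are a fixed vector plus $\sigma^{1/2}G^{1/2}\eta$, where $\eta\in\mathbb C^m$ and $|\eta|<1$. Moreover,

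$$\operatorname{dist}^2(x,U+\operatorname{span}y)=\sigma(1-|\eta|^2),\qquad d\langle y,x\rangle=\sigma^m\det G\,d\eta.\tag{2.3}$$

### 2.2 Random coefficients

**Lemma 2.1.** *Under $\mathcal M$, the moments $c_0,\dots,c_n$ have Lebesgue density proportional to*

$$\rho_n=D_n^{\kappa n+\delta-r}\,D_{n-1}^{-(\kappa(n+1)+\delta+r)}$$

*on the set of positive definite block Toeplitz matrices. Its restriction to $c_0=I$ is the density under $\mathbf P_r^\delta$.*

*Proof.* By (2.1), $c_n$ equals $Y_{n-1}^*\alpha_{n-1}X_{n-1}$ plus a function of the earlier moments. Hence $dc_n=H_{n-1}^{2r}d\alpha_{n-1}$. Since $H_n=H_{n-1}\det(I-\alpha_{n-1}^*\alpha_{n-1})$, we get

$$\rho_n\,dc_n=\rho_{n-1}\det(I-\alpha_{n-1}^*\alpha_{n-1})^{\kappa n+\delta-r}d\alpha_{n-1}.$$

Now use induction from $\rho_0=\det(c_0)^{\delta-r}$. ∎

It follows that $\mathcal M$ is invariant under rotations, under the reflection $z\mapsto\bar z$, and under constant loops with $|\det g|=1$.

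The *pivots* of a positive definite matrix are the ratios of its consecutive leading principal minors. Suppose $\alpha$ has density proportional to $\det(I-\alpha^*\alpha)^a$. Following Hua, integrate out its columns from the last to the first. This shows that the $j$th pivot of $I-\alpha^*\alpha$ is $1-|y_j|^2$, where the $y_j\in\mathbb C^r$ are independent with densities proportional to $(1-|y_j|^2)^{a+r-j}$. The vector $y_1$ is the first column of $\alpha$.

For $\alpha_k$, the pivots are therefore independent $\mathrm{Beta}(\kappa(k+1)+\delta+1-j,\,r)$ variables. In particular,

$$\mathbb E\,\alpha_k^*\alpha_k=\frac{r}{\kappa(k+1)+\delta+r}\,I,\qquad \mathbb E\|\alpha_k\|^4=O(k^{-2}),\tag{2.4}$$

and $\alpha_k\to0$ almost surely.

We also use a standard fact about finite measures. If $P'=Z_nP$ on an increasing sequence of generating $\sigma$-fields, then $\lim Z_n$ is the density of the absolutely continuous part of $P'$. If this limit is $P$-almost surely positive, then $P\ll P'$.

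**Lemma 2.2.** *The following hold under $\mathbf P_r^\delta$.*

*(a) The matrices $n^{r/\kappa}R_n$ and $n^{r/\kappa}L_n$ converge almost surely to positive definite limits $R$ and $L$. The pivots of $R$ are independent. The $j$th is distributed as $\prod_{l=1}^rG_l^{1/\kappa}$, for independent gamma variables $G_l$ of shapes $1+(\delta+l-j)/\kappa$.*

*(b) The laws $\mathbf P_r^\delta$ are all equivalent, and $d\mathbf P_r^{\delta'}/d\mathbf P_r^\delta\propto H^{\delta'-\delta}$, where $H=\det R$.*

*(c) $A_n$ converges almost surely to a limit $A$. For large $\delta$, $\mathbb E\big(\|A\|^2+\|R\|\|R^{-1}\|\big)<\infty$.*

Part (a) is a matrix form of the Fyodorov–Bouchaud formula [8], proved as in [4].

*Proof.* (a) We have $R_{n+1}=X_n^*(I-\alpha_n^*\alpha_n)X_n$. By (2.4), $n^{r/\kappa}R_n$ is a positive matrix martingale up to scalar factors with a positive limit, so it converges.

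Unitary invariance of $\alpha_n$ lets us replace $X_n$ by the Cholesky factor of $R_n$. So at each step the pivots $\pi_{j,n}$ of $R_n$ are multiplied by the independent beta variables above. For $p>-(\kappa+\delta+1-j)$,

$$\mathbb E\,\pi_{j,n}^p=\prod_{k=1}^n\prod_{l=1}^r\frac{\kappa k+\delta+l-j}{\kappa k+\delta+l-j+p}\sim n^{-rp/\kappa}\prod_{l=1}^r\frac{\Gamma(1+\frac{\delta+l-j+p}{\kappa})}{\Gamma(1+\frac{\delta+l-j}{\kappa})}.\tag{2.5}$$

This identifies the limiting pivots, and shows that $R>0$. Reflection exchanges $R_n$ and $L_n$.

(b) On the first $n$ coefficients the density is $H_n^{\delta'-\delta}/\mathbb EH_n^{\delta'-\delta}$. By (a) and (2.5) it has a positive finite limit proportional to $H^{\delta'-\delta}$. The same holds with $\delta$ and $\delta'$ exchanged.

(c) By (b), we may take $\delta$ large. Comparing coefficients in (2.2) gives

$$A_{n+1}-A_n=X_n^{-1}\alpha_{n-1}^*\alpha_nX_n,$$

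so $A_n$ is a martingale. We have $\|R_n\|\|R_n^{-1}\|\le(\operatorname{tr}R_n)^r/\det R_n$, and each diagonal entry of $R_n$ has the law of $\pi_{1,n}$. By (2.5), the second moment of $\|R_n\|\|R_n^{-1}\|$ is bounded in $n$ when $\delta$ is large. Then (2.4) and the Cauchy–Schwarz inequality give $\mathbb E\|A_{n+1}-A_n\|^2=O(n^{-2})$. ∎

For $\nu=b^*\mu b$ we have $R(\nu)=b^*R(\mu)b$ and $A(\nu)=b^{-1}A(\mu)b$. These limits, and $L$, therefore exist $\mathcal M$-almost everywhere.

### 2.3 Traces of block CMV matrices

In the basis obtained by orthonormalizing $I,zI,z^{-1}I,z^2I,\dots$, multiplication by $z$ is the block CMV matrix

$$\mathcal C=\big(\Theta(\alpha_0)\oplus\Theta(\alpha_2)\oplus\cdots\big)\big(I\oplus\Theta(\alpha_1)\oplus\Theta(\alpha_3)\oplus\cdots\big).$$

Here $\Theta(\alpha)$ is a $2r\times2r$ unitary matrix. Its diagonal blocks are $\alpha$ and $\alpha^*$ up to sign, and its off-diagonal blocks are $(I-\alpha^*\alpha)^{1/2}$ and $(I-\alpha\alpha^*)^{1/2}$. For $U_n$, the last $\Theta$ is reduced to its upper left block.

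Let $\Pi_n$ project onto the first $n+1$ blocks, which span a shift of $V_n$. Put

$$S_n(f)=\frac d{dt}\Big|_{t=0}\log D_n(e^{tf}\nu)=\operatorname{tr}\big(\Pi_nf(\mathcal C)\big),\qquad \vartheta_k(f)=S_k(f)-S_{k-1}(f).$$

Thus $\vartheta_k(f)$ is the trace of the $k$th diagonal block of $f(\mathcal C)$, and is also the derivative of $\log H_k$.

**Lemma 2.3.** *Let $f,g$ be real trigonometric polynomials of mean zero. There is $C=C(r,f,g)$ with the following properties.*

*(a) For both $\mathcal C$ and $U_n$, the variable $\vartheta_k(f)$ is bounded by $C$, has mean zero, and depends only on the coefficients with indices within $C$ of $k$. For $\mathcal C$, the sums $S_n(f)$ converge almost surely and in $L^2$. Their limit is denoted $[\varphi,f]$.*

*(b) The derivative of $S_n(f)$ along $\nu\mapsto e^{tg}\nu$ is bounded by $C$. At any $\nu$ with $\alpha_k\to0$, this derivative tends to $r[f,g]$, and $\vartheta_n(f)\to0$.*

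*(c) Almost surely $\operatorname{tr}f(U_n)\to[\varphi,f]$.*

*Proof.* Boundedness and locality follow from unitarity and the band structure. A rotation by $\theta$ preserves the law and multiplies $\vartheta_k(z^m)$ by $e^{im\theta}$, so the mean is zero.

An entry of $\mathcal C^m$ is a sum over walks that use the two factors of $\mathcal C$ alternately. An off-diagonal block moves the walk on in its current direction, and a diagonal block turns it around. Away from the left end, a closed walk must turn at two different coefficients. So for $k>C$,

$$|\vartheta_k(f)|\le C\sum_{k-C\le i<j\le k+C}\|\alpha_i\|\,\|\alpha_j\|.\tag{2.6}$$

By (2.4), $\mathbb E\vartheta_k^2=O(k^{-2})$ for $\mathcal C$. The series $\sum\vartheta_k$ splits into finitely many series of independent centered terms, which proves (a). Near the end of $U_n$, only the last coefficient fails to be small, so (2.6) also gives (c).

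The derivative in (b) equals $\operatorname{tr}\big(\Pi_nf(\mathcal C)(1-\Pi_n)g(\mathcal C)\Pi_n\big)$. It is a bounded continuous function of the $\alpha_j$ with $|j-n|\le C$. When these vanish, it takes the same value as for Lebesgue measure, namely $r[f,g]$. ∎

## 3 The finite ensembles via biasing

As in [18], we compare with a classical ensemble. Let $U$ be Haar distributed on $U(rn)$, and consider its spectral measure for the first $r$ coordinates. This is $\sum_jq_jq_j^*\delta_{z_j}$. The $z_j$ have density proportional to $|\Delta|^2$, and independently the $q_j\in\mathbb C^r$ are the columns of the first $r$ rows of a Haar matrix.

The Verblunsky coefficients of this measure are independent, and $\alpha_k$ is an $r\times r$ corner of a Haar matrix in $U(r(n-k))$ [9, 16]. Indeed, once $U$ is revealed on the Krylov space corresponding to $V_{k-1}$, it acts as a Haar map between two spaces of dimension $r(n-k)$. By (2.1), $\alpha_k$ is a corner of that map. So $\alpha_{n-1}$ is Haar unitary, and for $k\le n-2$ the density of $\alpha_k$ is proportional to $\det(I-\alpha^*\alpha)^{r(n-k)-2r}$.

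For a normalized measure,

$$H_{n-1}=\prod_{k\le n-2}\det(I-\alpha_k^*\alpha_k),\qquad D_{n-1}=\prod_{k\le n-2}\det(I-\alpha_k^*\alpha_k)^{n-1-k}.$$

Comparing exponents, the spectral measure of $U_n$ is that of $U$ biased by $H_{n-1}^{\kappa n+\delta}D_{n-1}^{-\kappa-r}$.

Release its total mass as before, and call the resulting $\sigma$-finite law $\mathcal M_n$. Write $\nu=\sum_jx_jx_j^*\delta_{z_j}$ with $x_j=b^*q_j$. Lebesgue measure $dx$ is proportional to $\det(c_0)^{rn-r}dc_0\,dq$, where $dq$ is the invariant measure. Therefore

$$d\mathcal M_n\propto|\Delta(z)|^2\,D_{n-1}^{\kappa n+\delta-\kappa-r}\,D_{n-2}^{-(\kappa n+\delta)}\,dz\,dx .\tag{3.1}$$

*Proof of Theorem 1.2(a).* We first check that reversing $\alpha_0,\dots,\alpha_{n-2}$ preserves the eigenvalue law. For $r=1$ this is in [14]. Put $Z=\operatorname{diag}(zI,I)$ and

$$J(\alpha)=\begin{pmatrix}I&-\alpha^*\\-\alpha&I\end{pmatrix}\begin{pmatrix}(I-\alpha^*\alpha)^{-1/2}&0\\0&(I-\alpha\alpha^*)^{-1/2}\end{pmatrix}.$$

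The eigenvalues are the zeros of $\det\Phi_n$. By (2.2), these are the zeros of

$$\det\Big[(I,\,I)\,ZJ(\alpha_0)Z\cdots J(\alpha_{n-2})Z\begin{pmatrix}I\\-\alpha_{n-1}\end{pmatrix}\Big].$$

Transpose this product, using $J(\alpha)^{\mathsf T}=J(\bar\alpha)$. With $u=-\alpha_{n-1}^{\mathsf T}$, move $\operatorname{diag}(I,u)$ from the left end to the right end. The result is the same expression for the sequence $u\bar\alpha_{n-2},\dots,u\bar\alpha_0,-u$. By unitary invariance, this sequence has the reversed law.

In the reversed sequence, position $k$ has exponent

$$(r+s)(n-1-k)-r=\big[r(n-k)-2r\big]+s(n-1-k).$$

The corresponding measure is therefore the spectral measure of $U$ biased by $D_{n-1}^s$. For $\sum q_jq_j^*\delta_{z_j}$ we have $D_{n-1}=|\det M(z,\bar q)|^2$, which gives (1.3).

For real points, the two special cases are [18, Theorem 3.5 and Lemma 6.2]. Now substitute $z_j=(\lambda_j-\mathrm i)/(\lambda_j+\mathrm i)$. Up to constants, this multiplies both $\det M$ and $\prod_j\Delta(\mathcal A_j)$ by $\prod_j(\lambda_j+\mathrm i)^{1-n}$. It multiplies $\Delta\cdot\operatorname{Pf}$ by the square of that factor. So the identities carry over to the circle. ∎

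## 4 Polynomial loops

Let $r\ge2$. No $V_n$ is preserved by the loop

$$g_u=I+uzE_{1r},\qquad u\in\mathbb C.$$

However, $g_u$ does preserve $W_n=V_{n-1}\oplus\mathbb Cz^ne_1$. The key observation is that the law of the form on $W_n$ contains just one factor that $g_u$ changes.

Let $\mathcal G_n$ be the $\sigma$-field generated by the Gram matrix of $W_n$, that is, by $c_0,\dots,c_{n-1}$ and $c_ne_1$. Write $D(W_n)$ for its determinant.

**Proposition 4.1.** *For $n\ge1$, the density of these variables under $\mathcal M$ is proportional to*

$$D(W_n)^{\kappa n+\delta-1}\;D(W_{n-1})^{-(\kappa n+\delta+r-1)}\;D_{n-1}^{-(\kappa+r)}.\tag{4.1}$$

*Proof.* Apply (2.3) with $x=z^ne_1$, $U=zV_{n-2}$ and $y_i=e_i$. Then

$$\sigma=\frac{D(W_{n-1})}{D_{n-2}},\qquad\det G=\frac{D_{n-1}}{D_{n-2}},\qquad 1-|\eta|^2=\frac{D(W_n)}{\sigma D_{n-1}}.$$

By (2.1), $\eta$ is a column of $\alpha_{n-1}$, up to unitary factors determined by the earlier moments. It is therefore independent of those moments, with density proportional to $(1-|\eta|^2)^{\kappa n+\delta-1}$. The required density is proportional to

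$$\rho_{n-1}\,(1-|\eta|^2)^{\kappa n+\delta-1}\,\sigma^{-r}(\det G)^{-1}.$$

The powers of $D_{n-2}$ cancel, and (4.1) remains. ∎

*Proof of Theorem 1.1(ii).* The loop $g_u$ acts unipotently on $W_n$ and $W_{n-1}$, so it preserves their Gram determinants. It also acts on the variables of $\mathcal G_n$ by a unipotent linear map, so it preserves Lebesgue measure. Hence, for $\mathcal G_n$-measurable $F\ge0$,

$$\int F(\nu^{g_u})\,\tau_n^{-(\kappa+r)}d\mathcal M=\int F\,d\mathcal M,\qquad\tau_n=\frac{D_{n-1}(\nu^{g_u})}{D_{n-1}(\nu)}.\tag{4.2}$$

To compute $\tau_n$, let $U$ be the span of the basis vectors of $V_{n-1}$ other than $x=z^{n-1}e_r$. Then $g_uV_{n-1}$ is spanned by $U$ and $x+uz^ne_1$. Modulo $U$, we have $z^ne_1=\Phi_ne_1-(A_n)_{r1}x$, and $\Phi_ne_1$ is orthogonal to $V_{n-1}$. Also $\operatorname{dist}^2(x,U)=1/(R_{n-1}^{-1})_{rr}$. Thus

$$\tau_n=|1-u(A_n)_{r1}|^2+|u|^2(R_n)_{11}(R_{n-1}^{-1})_{rr}.$$

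By Lemma 2.2, this converges almost everywhere to

$$\tau(g_u,\nu)=|1-uA_{r1}|^2+|u|^2R_{11}(R^{-1})_{rr}\in(0,\infty).\tag{4.3}$$

Let $\mathcal M'$ be the image of $\mathcal M$ under $g_u^{-1}$. By (4.2), it has density $\tau_n^{-(\kappa+r)}$ on $\mathcal G_n$. Work on sets in $\mathcal G_1$ where both measures are finite. Since the limit is positive, $\mathcal M\ll\mathcal M'$. The same argument for $-u$ gives $\mathcal M'\ll\mathcal M$. So $\mathcal M'=\tau^{-(\kappa+r)}\mathcal M$, which is (1.2) for $g_u$.

The loops satisfying (ii) form a group, because $\tau(gh,\nu)=\tau(g,\nu)\tau(h,\nu^g)$. This group contains $SL_r(\mathbb C)$, the loops $g_u$ and their reflections. Hence it contains all $I+uz^{\pm1}E_{ij}$ with $i\ne j$.

The matrix $\operatorname{diag}(z,z^{-1},1,\dots,1)$ is a product of these and constant matrices. Conjugation by its powers then produces all $I+uz^mE_{ij}$. These generate $SL_r(\mathbb C[z,z^{-1}])$, since the ring is Euclidean. ∎

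**Lemma 4.2.** *$\mathcal M$ is quasi-invariant under $g=\operatorname{diag}(z,1,\dots,1)$.*

*Proof.* The action is trivial for $r=1$, so let $r\ge2$. The loop $g$ maps the basis of $W_n^-=V_{n-1}\oplus\mathbb Cz^{-1}e_1$ to that of $W_n$. By reflection, (4.1) also holds with $W^-$ in place of $W$. So (4.2) holds for $g$ and all functions $F$ of the Gram matrix of $W_n^-$.

Now $gV_{n-1}$ is obtained from $V_{n-1}$ by replacing $e_1$ with $z^ne_1$. As above,

$$\tau_n=|\Phi_n(0)_{11}|^2+(R_n)_{11}(L_{n-1}^{-1})_{11}.$$

Here $\Phi_n(0)=-Y_{n-1}^{-1}\alpha_{n-1}X_{n-1}\to0$, so $\tau_n$ has a limit in $(0,\infty)$. The inverse of $g$ is its reflection, and we conclude as before. ∎

## 5 Scalar loops and Möbius maps

We consider two flows.

- The *scalar flow* is $\nu\mapsto e^{tf}\nu$, where $f$ is a real trigonometric polynomial of mean zero.
- The *Möbius flow* is $\nu\mapsto\psi_t\nu$, for a one-parameter group $\psi_t$. Here we put $f=\partial_t\log|\psi_t'|$ at $t=0$, which has mean zero and degree at most one.

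In either case, $\mathcal X$ denotes the derivative along the flow. We call $F$ *localized* if it vanishes unless $c_0$ lies in a compact set of positive definite matrices.

**Lemma 5.1.** *Let $F$ be a smooth localized function of finitely many moments, defined where their Toeplitz matrix is positive definite. Suppose $F$ and $\mathcal XF$ are bounded. Then*

$$\int\mathcal XF\,d\mathcal M=\begin{cases}\kappa\int F\,[\varphi,f]\,d\mathcal M&\text{for the scalar flow,}\\[2pt] 0&\text{for the Möbius flow.}\end{cases}$$

*Proof.* Both flows act on the coordinates $(z,x)$ in (3.1). Changing variables and differentiating at $t=0$ gives

$$\int(\mathcal XF+\Xi F)\,d\mathcal M_n=0,$$

where $\Xi$ is the logarithmic derivative of the measure (3.1). The formulas below show that $\Xi$ is bounded, which justifies the differentiation. Note that $S_{n-1}(f)=\sum_jf(z_j)$.

The scalar flow multiplies $x_j$ by $e^{tf(z_j)/2}$. Therefore

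$$\Xi=rS_{n-1}+(\kappa n+\delta-\kappa-r)S_{n-1}-(\kappa n+\delta)S_{n-2}=-\kappa S_{n-1}+(\kappa n+\delta)\vartheta_{n-1}.$$

The Möbius flow sends $(z_j,x_j)$ to $(\psi z_j,|\psi'(z_j)|^{\omega/2}x_j)$. Since $|\psi z-\psi w|^2=|\psi'(z)\psi'(w)|\,|z-w|^2$, the factor $|\Delta|^2dz\,dx$ contributes $r(n+\omega)S_{n-1}$.

The map $p\mapsto(\psi')^{-k/2}\,p\circ\psi$ is an automorphism of $V_k$ whose determinant has modulus one. Hence $D_k(\psi\nu)=D_k(|\psi'|^{\omega+k}\nu)$, and

$$\Xi=r(n+\omega)S_{n-1}+(\kappa n+\delta-\kappa-r)(\omega+n-1)S_{n-1}-(\kappa n+\delta)(\omega+n-2)S_{n-2}.$$

Substitute $S_{n-1}=S_{n-2}+\vartheta_{n-1}$. The coefficient of $S_{n-2}$ is then $\kappa+r+\delta-\kappa\omega=0$. So $\Xi$ is a constant multiple of $\vartheta_{n-1}$.

Both $F$ and $\mathcal XF$ depend only on $c_0$ and finitely many coefficients. By Lemma 2.3(a), there is $k_0$, independent of $n$, such that $\vartheta_k$ integrates to zero against $F$ for all $k\ge k_0$. This holds under both $\mathcal M_n$ and $\mathcal M$. For large $n$, the remaining terms have the same integrals under the two measures. This proves the lemma. ∎

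To integrate these identities, we use a class of functions preserved by both flows. A *test function* is a localized smooth function of finitely many integrals $\int\operatorname{tr}(a_i\,d\nu)$, where the $a_i$ are smooth and Hermitian. Test functions determine $\mathcal M$.

Lemma 5.1 extends to test functions. To see this, insert a cutoff in $c_0$ and approximate the $a_i$ in $C^1$ by trigonometric polynomials.

*Proof of Theorem 1.1(iii).* For a test function $F$, the derivative of $t\mapsto\int F(\psi_t\nu)\,d\mathcal M$ vanishes for all $t$. One-parameter groups generate the Möbius group. ∎

**Proposition 5.2.** *For every real trigonometric polynomial $f$ of mean zero and every measurable $F\ge0$,*

$$\int F(e^f\nu)\exp\Big(-\kappa[\varphi,f]-\frac{\kappa r}2[f,f]\Big)d\mathcal M=\int F\,d\mathcal M.\tag{5.1}$$

*Proof.* Put $T=[\varphi,f]$ and $q=r[f,f]$, and take $G\in C_c^\infty(\mathbb R)$. Apply Lemma 5.1 to $F\cdot G(S_n(f))$, and let $n\to\infty$ using Lemma 2.3. We obtain

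$$\int\Big(G(T)\,\mathcal XF+\big(qG'(T)-\kappa TG(T)\big)F\Big)d\mathcal M=0.$$

This holds first for test functions with polynomial $a_i$, and then by approximation for all test functions.

The function $G_t(x)=G(x+tq)e^{-\kappa tx-\kappa qt^2/2}$ satisfies $\partial_tG_t=qG_t'-\kappa xG_t$. So $\int F(e^{tf}\nu)G_t(T)\,d\mathcal M$ does not depend on $t$. Take $F\ge0$, let $G\uparrow1$, and compare $t=0$ with $t=1$. ∎

*Proof of Theorem 1.2(b).* For $\delta=0$, the measure $\mathcal M$ is the law of $a^*\mu a$, where $a$ is distributed by Haar measure on $GL_r(\mathbb C)$. This Haar measure is invariant on both sides, and $\varphi$ does not depend on $a$.

Apply (5.1) to a function of $c_0$ and integrate over $a$. This gives

$$\mathbb E\,e^{-\kappa[\varphi,f]}=e^{\kappa r[f,f]/2}$$

for all $f$. So the variables $[\varphi,f]$ are jointly Gaussian and centered, with variances $r[f,f]/\kappa$. Lemma 2.3(c) completes the proof. ∎

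## 6 Corners and Gaussian fields

### 6.1 Integrating out the last coordinate

We remove the vectors $z^qe_r$ one at a time. Each step consists of a beta integral and an integral of Gindikin–Karpelevich type.

*Proof of Theorem 1.3(a).* Write $p=r-1=\delta$, $E=\operatorname{span}(e_1,\dots,e_p)$ and $e=e_r$. Fix $n\ge1$ and the moments of the corner up to order $n$, with total mass $I$. Denote the corner's Toeplitz determinants by $D_k'$. Constants below do not depend on the corner.

Let $D(m,q)$ be the Gram determinant of the vectors $z^ie_l$ ($0\le i\le m$, $l\le p$) and $z^je$ ($0\le j\le q$). Thus $D(m,-1)=D_m'$.

*Stages.* For $0\le q\le n$, the variables of stage $q$ are

$$u_j=(\langle e_l,z^je\rangle)_{l\le p}\quad(-n\le j\le q),\qquad v_j=\langle e,z^je\rangle\quad(0\le j\le q).$$

Let $N_q$ be the group of shears $e\mapsto e+\sum_{i=0}^{n-q}z^i\xi_i$ with $\xi_i\in E$. It acts on these variables and preserves Lebesgue measure. It also preserves $d=D(n,0)/D_n'$ and

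$$\Lambda_q=D(n,q)^{\kappa q-1}\,D(n-1,q-1)^{-B}\,D(n,q-1)^{\kappa(n-q)},\qquad B=\kappa(n+1)+2p+1.$$

Note that $\Lambda_n=\rho_n$.

Each orbit meets the slice $u_0=u_{-1}=\dots=u_{q-n}=0$ exactly once. The quotient of Lebesgue measure by $d\xi$ is $(D'_{n-q})^2$ times Lebesgue measure on this slice. Choose $\chi\ge0$ with $\int_0^\infty\chi(x)\,dx/x=1$. Let $I_q$ be the integral of $\Lambda_q\chi(d)$ over the positive definite forms, with respect to the quotient measure.

*The first stage.* On the slice $u_0=0$, the measure $\Lambda_n\,du\,dv$ is invariant under $e\mapsto\lambda e$ for $\lambda>0$. Indeed, it is multiplied by $\lambda^2$ raised to the power

$$(\kappa n-1)(n+1)-nB+2np+2n+1=0.$$

Both $d$ and $v_0$ scale by $\lambda^2$. Hence $I_n$ is the integral of $\rho_n$ over $u_0=0$, $v_0=1$. By Lemma 2.1, this is proportional to the density of the corner.

*The last stage.* On the slice of stage $0$, all $u_j$ vanish and $d=v_0$. Therefore

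$$I_0=(D_n')^{\kappa n+1}(D_{n-1}')^{-B}.$$

By Lemma 2.1, this is proportional to the density of $\mathbf P_p^{p+1}$. It remains to show that $I_q$ is a constant multiple of $I_{q-1}$ for $1\le q\le n$.

*The inductive step.* First integrate over $(u_q,v_q)$. Use (2.3) with $x=z^qe$ and $y_i=e_i$, $1\le i\le r$. Take for $U$ the span of $z^iE$ ($1\le i\le n$) and $z^je$ ($1\le j<q$). Then

$$\sigma=\frac{D(n-1,q-1)}{D(n-1,q-2)},\qquad\det G=\frac{D(n,q-1)}{D(n-1,q-2)},\qquad D(n,q)=D(n,q-1)\,\sigma\,(1-|\eta|^2).$$

The integral over $\eta$ converges because $\kappa q-1>-1$. With $k=\kappa(n+1-q)+p+1$, the integral of $\Lambda_q$ is a constant times

$$D(n,q-1)^{\kappa n}\,D(n-1,q-1)^{-k}\,D(n-1,q-2)^{-(\kappa q+r)}.\tag{6.1}$$

Next, pass from $N_q$ to $N_{q-1}$ by integrating over the shears $e\mapsto e+z^{n-q+1}\xi$. In (6.1), only the middle factor changes. Its Gram determinant becomes

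$$D(n-1,q-2)\,\operatorname{dist}^2(z^{q-1}e+z^n\xi,\,U_0),$$

where $U_0$ is the space defining $D(n-1,q-2)$.

The squared distance is quadratic in $\xi\in\mathbb C^p$. Its minimum is $D(n,q-1)/D(n,q-2)$, and its Hermitian form has determinant $D(n,q-2)/D(n-1,q-2)$. Since $k>p$, the middle factor integrates to a constant times

$$D(n-1,q-2)^{1-k}\,D(n,q-1)^{p-k}\,D(n,q-2)^{k-p-1}.$$

Insert this into (6.1). The exponents of $D(n,q-1)$, $D(n-1,q-2)$ and $D(n,q-2)$ become $\kappa(q-1)-1$, $-B$ and $\kappa(n-q+1)$, respectively. The result is exactly $\Lambda_{q-1}$. ∎

### 6.2 The independent fields

*Proof of Theorem 1.3(b) and (c).* By Lemma 2.2(b), biasing $\mathbf P_{r-1}^r$ by $H^{-2}$ gives $\mathbf P_{r-1}^{r-2}$. Together with (a) and induction on $r$, this proves (b). It also shows that Lemmas 2.2 and 2.3 supply almost sure limits for every corner.

For (c), fix a real trigonometric polynomial $f$ of mean zero. By Proposition 5.2 and Fubini's theorem, for almost every $\nu$, the coefficients of all corners of $e^{tf}\nu$ tend to zero for almost every $t$. Integrating Lemma 2.3(b) over $t\in[0,1]$ gives, almost everywhere,

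$$\varphi_j(e^f\nu)=\varphi_j(\nu)+f,\qquad H\big((e^f\nu)^{(j)}\big)=H(\nu^{(j)}).\tag{6.2}$$

Take $\delta=r-1$. In Cholesky coordinates, $\det(c)^{\delta-r}dc$ is proportional to $\prod_jb_{jj}^{2\delta-2j+1}db$. Left multiplication by an upper triangular $a$ with positive diagonal multiplies this measure by

$$m(a)=\prod_ja_{jj}^{4(r-j)}.$$

Write $e^f\mu=a^*\mu_fa$ with $\mu_f$ normalized and $a$ as above. Then $e^f\nu=(ab)^*\mu_f(ab)$. Apply (5.1) to the product of a function of $b$ and a function $F_0\ge0$ of $\mu$, and integrate over $b$. This yields

$$\mathbb E\big[F_0(\mu_f)\,m(a)^{-1}e^{-\kappa[\varphi,f]-\kappa r[f,f]/2}\big]=\mathbb E\,F_0(\mu).$$

Let $W=\prod_{j<r}H(\mu^{(j)})^{-2}$. By (6.2) and the homogeneity of $H$, we have $W(\mu_f)=m(a)W(\mu)$. The fields $\varphi_j$ are unchanged by constant upper triangular matrices, and $\varphi=\sum_j\varphi_j$.

Now choose $F_0=W\exp(-\kappa\sum_j[\varphi_j,f_j])$, for real trigonometric polynomials $f_j$ of mean zero. The last display says that

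$$\widetilde{\mathbb E}\exp\Big(-\kappa\sum_j[\varphi_j,f_j]-\frac\kappa2\sum_j[f_j,f_j]\Big)\in(0,\infty]$$

is unchanged when the same $f$ is added to every $f_j$. Take $f=-f_r$. By (b) and induction on $r$, the expectation equals $1$.

So the $\varphi_j$ are independent centered Gaussian fields with $\operatorname{Var}[\varphi_j,f]=[f,f]/\kappa$. This is the covariance $-\frac2\kappa\log|z-w|$. ∎

## 7 Smooth loops

Möbius invariance turns the single loop $g_u$ into a family rich enough to approximate every smooth unipotent loop in total variation.

**Proposition 7.1.** *For $r\ge2$ and $h\in C^\infty(\mathbb T)$, the measure $\mathcal M$ is quasi-invariant under $I+hE_{1r}$.*

*Proof.* By Lemma 2.2(b), we may take $\delta$ large. Fix a smooth $\chi\ge0$ with compact support in the positive definite cone, and put $\mathfrak m=\chi(c_0)\mathcal M$.

Let $\mathfrak m^h$ be the image of $\mathfrak m$ under $I+hE_{1r}$, and let $\ell(h)=\|\mathfrak m^h-\mathfrak m\|$ be the total variation distance. Then

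$$\|\mathfrak m^{h+h'}-\mathfrak m^{h'}\|=\ell(h),$$

so $\ell$ is subadditive. It is also lower semicontinuous under uniform convergence, since $\mathfrak m^h$ is weakly continuous in $h$.

Let $\psi_w(z)=(z-w)/(1-\bar wz)$ and $\varepsilon=1-|w|$. We claim that

$$\ell(u\psi_w)\le C|u|\,\varepsilon^{-C}\qquad\text{for }|u|\le1.\tag{7.1}$$

By Theorem 1.1(iii), $\psi_w$ carries $\mathfrak m$ to $\chi_w\mathcal M$, where

$$\chi_w(\nu)=\chi\Big(\int|(\psi_w^{-1})'|^\omega\,d\nu\Big).$$

It also conjugates the action of $I+u\psi_wE_{1r}$ to that of $g_u$. Hence, by (1.2),

$$\ell(u\psi_w)=2\int\Big(\chi_w(\nu)-\chi_w(\nu^{g_u})\,\tau(g_u,\nu)^{-(\kappa+r)}\Big)_+d\mathcal M .$$

The integrand vanishes outside the set $K=\{C^{-1}\varepsilon^\omega I\le c_0\le C\varepsilon^{-\omega}I\}$, and $\mathcal M(K)\le C\varepsilon^{-C}$. On $K$ we have

$$|\chi_w(\nu^{g_u})-\chi_w(\nu)|\le C|u|\varepsilon^{-C}.$$

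By (4.3), we also have on $K$

$$(1-\tau^{-(\kappa+r)})_+\le(\kappa+r)(\tau-1)_+\le C|u|\varepsilon^{-C}\big(1+\|A(\mu)\|^2+\|R(\mu)\|\|R(\mu)^{-1}\|\big).$$

Lemma 2.2(c) now gives (7.1).

For $m\ge1$,

$$\int_0^{2\pi}e^{\mathrm i(m-1)\theta}\,\psi_{\rho e^{\mathrm i\theta}}(z)\,\frac{d\theta}{2\pi}=(1-\rho^2)\rho^{m-1}z^m .$$

Take $\rho=m/(m+1)$ and approximate the integral by Riemann sums. Subadditivity, semicontinuity and (7.1) give $\ell(uz^m)\le C|u|m^C$ for all $u$. Reflection gives the same bound for $z^{-m}$.

Let $h_N$ be the $N$th partial Fourier sum of $h$. Then

$$\|\mathfrak m^h-\mathfrak m^{h_N}\|=\ell(h-h_N)\le C\sum_{|m|>N}|\hat h(m)|\,|m|^C\longrightarrow0 .$$

Each $\mathfrak m^{h_N}$ is absolutely continuous with respect to $\mathcal M$, by Theorem 1.1(ii). Hence so is $\mathfrak m^h$. As $\chi$ is arbitrary, the image of $\mathcal M$ under $I+hE_{1r}$ is absolutely continuous. Applying this to $-h$ gives equivalence. ∎

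*Proof of Theorem 1.1(i).* The group of smooth loops in $SL_r(\mathbb C)$ is connected, so it is generated by any neighborhood of the identity. Near the identity, Gaussian elimination writes each loop as a product of loops $I+hE_{ij}$ with $i\neq j$. Proposition 7.1 and conjugation by constants therefore cover all smooth loops in $SL_r(\mathbb C)$.

Next let $f$ be smooth and real with mean zero, and let $f_N$ be its partial Fourier sums. By Theorem 1.3, $[\varphi,f_N]$ converges almost everywhere. So the exponential factors in (5.1) converge to some $Z\in(0,\infty)$. Fatou's lemma gives

$$\int F(e^f\nu)\,Z\,d\mathcal M\le\int F\,d\mathcal M$$

for continuous localized $F\ge0$. Hence the image of $\mathcal M$ under $\nu\mapsto e^f\nu$ is absolutely continuous. Using $-f$ as well gives equivalence.

Positive constants multiply $\mathcal M$ by a constant, and scalar loops of modulus one act trivially. Finally, every smooth loop in $GL_r(\mathbb C)$ is a product of a power of $\operatorname{diag}(z,1,\dots,1)$, a scalar loop $e^h$, and a loop in $SL_r(\mathbb C)$. Lemma 4.2 handles the first factor. ∎
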